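\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{criterion}{Homotopy Criterion}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Top}{\mathit{Top}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\begin{frontmatter}

\title{Topological and smooth classification of sphere bundles over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the total spaces of linear $S^q$-bundles over $S^n$ up to homeomorphism for all $n,q\geq 2$, and give necessary and sufficient conditions for two of them to be diffeomorphic. For $n\geq q+2$ the homeomorphism criterion consists of two equations in homotopy groups, together with a Kervaire invariant when $n=6,14,30,62,126$. For $n=q+1$ it is an explicit congruence, which completes the homeomorphism classification of $S^7$-bundles over $S^8$. We also find stably parallelizable sphere bundles over spheres which are homotopy equivalent but not homeomorphic.
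\end{abstract}

\end{frontmatter}

\section{Introduction}
\label{intro}

A linear $S^q$-bundle over $S^n$ is determined by its characteristic map $\xi\in\pi_{n-1}(SO(q+1))$, but different bundles may have the same total space $M_\xi$. The classification of the $M_\xi$ up to homotopy equivalence is now complete. James and Whitehead \cite{JW1,JW2} treated the bundles with a section and the range $n\geq q+2$, and Sasao \cite{Sasao} extended their results to fibrations. The case $n=q+1$ is due to James \cite{James} for $n\neq4,8$, to Crowley and Escher \cite{CE} for $n=4$, and to Zhu and Pan \cite{ZP1,ZP2} for $n=8$.

The classification of the $M_\xi$ as manifolds, which began with Milnor \cite{Mil56} and Tamura \cite{Tamura}, has remained incomplete. Crowley and Escher \cite{CE} settled it for $S^3$-bundles over $S^4$. For $S^7$-bundles over $S^8$, Grey \cite{Grey} found the diffeomorphism types, while the homeomorphism types are known only in part \cite{Grey,RM1}. Raj and Macko \cite{RM2} recently computed the topological structure sets of $S^{4k-1}$-bundles over $S^{4k}$ as a step towards classifying them. For $|n-q|\leq1$ the total spaces are highly connected, and the work of Wall \cite{Wall62,Wall67} and Crowley \cite{Crowley} classifies them smoothly up to connected sum with homotopy spheres. For $n\geq q+2$ the closest earlier work we know is that of Levine \cite{Levine} and Sato \cite{Sato} on automorphisms of a product of two spheres and the manifolds obtained by gluing along them. In this paper we treat the homeomorphism and diffeomorphism problems for all $n,q\geq2$.

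We first fix some notation. Let $G_{q+1}$ be the monoid of self-homotopy equivalences of $S^q$ and $\Top(m)$ the group of homeomorphisms of $\R^m$. The stable versions are $O\to\Top\to G$, and $S$ denotes stabilization. A characteristic map $\xi$ has images
\[
\alpha(\xi)\in\pi_{n-1}(S^q),\qquad J\xi\in\pi_{n-1}(G_{q+1}),\qquad S\xi\in\pi_{n-1}(O)\subset\pi_{n-1}(\Top).
\]
These are the obstruction to a section, the fibre homotopy type and the stable class. We write $\alpha$ for $\alpha(\xi)$. The inclusion of the based maps in $G_{q+1}$ induces a homomorphism
\[
\rho:\pi_{n+q-1}(S^q)\longrightarrow\pi_{n-1}(G_{q+1}).
\]

\textbf{Orientations.} Reversing the orientation of the base replaces $\xi$ by $-\xi$. Reversing that of the fibre replaces $\xi$ by its conjugate $\bar\xi$ under a reflection. We call $\pm\xi$ and $\pm\bar\xi$ the \emph{reorientations} of $\xi$; their total spaces are diffeomorphic. If $q$ is even, then $\bar\xi=\xi$.

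\medskip

For $n\geq q+2$ the homotopy classification of \cite{JW2,Sasao} can be put in the following form, which is recovered in Section \ref{sec:htpy}.

\begin{criterion}
Let $n\geq q+2$. Then $M_\xi\simeq M_{\xi'}$ if and only if, after reorienting $\xi'$, there is $\beta\in\pi_{n+q-1}(S^{n-1})$ with $J\xi'=J\xi+\rho(\alpha\circ\beta)$.
\end{criterion}

Let $n\geq q+2$ and $C=O$ or $\Top$. The group $C(n-1)$ acts on $S^{n-1}=\R^{n-1}\cup\{\infty\}$. For $v\in\pi_q(C(n-1))$, let $\beta(v)\in\pi_{n+q-1}(S^{n-1})$ be its image under the $J$-homomorphism; the signs of $\beta$ and $\rho$ are fixed in Section \ref{sec:htpy}. Define automorphisms of $S^{n-1}\times S^q$ by
\begin{align}
\phi_\xi(s,x)=(s,\xi(s)x),\qquad \psi_v(s,x)=(v(x)s,x). \label{equ:phipsi}
\end{align}
The equation
\begin{align}
J\xi'=J\xi+\rho(\alpha\circ\beta(v)) \label{equ:main}
\end{align}
holds exactly when $\pr_2\phi_\xi\psi_v\phi_{\xi'}^{-1}$ extends to a map $D^n\times S^q\to S^q$. The inverse image of a point under such an extension is a framed $n$-manifold bounded by a sphere. It defines an element
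\[
\omega_C(\xi,\xi',v)\in \mathrm{Coker}\big(\pi_n(G_{q+1})\to\pi_n(G/C)\big);
\]
see Section \ref{sec:normal}. For $C=\Top$ and $n\equiv2$ (mod $4$), this element is given by the Kervaire invariant of the framed manifold.

\begin{theorem}\label{thm:top}
Let $n\geq q+2$. The manifolds $M_\xi$ and $M_{\xi'}$ are homeomorphic if and only if, after reorienting $\xi'$, there is $v\in\pi_q(\Top(n-1))$ such that
\begin{enumerate}[(1)]
\item $J\xi'=J\xi+\rho(\alpha\circ\beta(v))$ in $\pi_{n-1}(G_{q+1})$;
\item $S\xi'=S\xi-Sv\circ\alpha$ in $\pi_{n-1}(\Top)$;
\item if $n\in\{6,14,30,62,126\}$, the Kervaire invariant $\omega_{\Top}(\xi,\xi',v)$ is zero.
\end{enumerate}
\end{theorem}

For most $n$ the homotopy groups of $\Top$ can be removed from the statement. The Kervaire invariant of $\beta\in\pi_{n+q-1}(S^{n-1})$ means that of its stable class; it is zero unless $q\in\{2,6,14,30,62,126\}$ \cite{Browder,HHR}.

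\begin{corollary}\label{cor:top}
Suppose that $n\geq q+2$ and that $n+2$ is not a power of $2$.
\begin{enumerate}[(I)]
\item $M_\xi$ and $M_{\xi'}$ are homeomorphic if and only if, after reorienting $\xi'$, we have $J\xi'=J\xi+\rho(\alpha\circ\beta)$ for some $\beta$ of Kervaire invariant zero and, when $4\mid n$, the Pontryagin classes $p_{n/4}(\xi)$ and $p_{n/4}(\xi')$ are equal.
\item If moreover $q\notin\{2,6,14,30,62,126\}$, and either $4\nmid n$ or $n>2q+2$, then homotopy equivalent $S^q$-bundles over $S^n$ are homeomorphic.
\end{enumerate}
\end{corollary}

The smooth classification also involves Milnor's homotopy sphere \cite{Mil59}
\[
\Sigma(\xi,v)=(S^{n-1}\times D^{q+1})\cup_{\phi_\xi\psi_v}(D^n\times S^q),\qquad v\in\pi_q(O(n-1)).
\]

\begin{theorem}\label{thm:diff}
Let $n\geq q+2$. The manifolds $M_\xi$ and $M_{\xi'}$ are diffeomorphic if and only if, after reorienting $\xi'$, there is $v\in\pi_q(O(n-1))$ such that (\ref{equ:main}) holds, $\omega_O(\xi,\xi',v)=0$, and $\Sigma(\xi,v)$ is the standard sphere.

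If also $n\leq 2q-2$ and $q\equiv2,4,5,6$ (mod $8$), this happens only when $\xi'$ is a reorientation of $\xi$.
\end{theorem}

Now let $n=q+1=4k$ and fix a generator $\gamma$ of $\pi_{4k-1}(O)$. A bundle is determined by its Euler number $e$ and the integer $c$ with $S\xi=c\gamma$, and we denote its total space by $M(e,c)$. Here $c\equiv e$ (mod $2$) if $k\leq2$, and $e$ is even if $k\geq3$. After reorienting, $e\geq0$, and then $e$ is determined by the homology of $M(e,c)$. Write $(a,b)$ for the greatest common divisor. For $k\geq 2$ let $j_k$ be the order of the image of $J$ in $\pi^s_{4k-1}$, let $\theta_k=|bP_{4k}|$, and put
\[
d_k=\frac{\theta_k}{(\theta_k,j_k)},\qquad m_k(e)=\mathrm{lcm}\Big((e,j_k),\ \frac{e}{(e,d_k)}\Big).
\]
For $k\geq3$ let $\Sigma_Q$ be the boundary of the plumbing of two copies of the disc bundle with $e=0$ and $c=1$. Let $\sigma_k$ be the order of this homotopy sphere; see \cite{KR,BS} for its computation.

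\begin{theorem}\label{thm:low}
Let $n\leq q+1$.
\begin{enumerate}[(I)]
\item Unless $n=q+1\equiv0$ (mod $4$) and the Euler number of $\xi$ is nonzero, $M_\xi$ and $M_{\xi'}$ are homeomorphic if and only if $\xi'$ is a reorientation of $\xi$.
\item Let $n=q+1=8$, $e>0$ and $\epsilon=\pm1$. There is a homeomorphism $M(e,c')\to M(e,c)$ of degree $\epsilon$ if and only if there is an integer $t$ with
\[
t^2\equiv\epsilon \pmod e,\qquad c'\equiv tc+t^2-\epsilon \pmod{2e/(e,7)}.
\]
\item Let $n=q+1=4k\geq12$ and $e>0$. Then $M(e,c)$ and $M(e,c')$ are
\begin{enumerate}[(1)]
\item homeomorphic if and only if $c'\equiv tc$ (mod $m_k(e)$) for some $t$ with $t^2\equiv1$ (mod $2e$);
\item diffeomorphic if and only if $c'\equiv tc$ (mod $e$) for some $t$ with $t^2\equiv1$ (mod $2e$), and $c'^2\equiv c^2$ (mod $2e\sigma_k$).
\end{enumerate}
\end{enumerate}
\end{theorem}

The only cases not listed, $n=q+1=4$ and the smooth case of $n=q+1=8$, are those of \cite{CE} and \cite{Grey}. Our last theorem shows that the Kervaire invariants in the dimensions of the fibre and of the base both occur.

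\begin{theorem}\label{thm:examples}~
\begin{enumerate}[(I)]
\item There are two linear $S^6$-bundles over $S^{15}$ whose total spaces are stably parallelizable and homotopy equivalent, but not homeomorphic.
\item There is a stably trivial and fibre homotopy trivial linear $S^{16}$-bundle over $S^{30}$ whose total space is not homeomorphic to $S^{30}\times S^{16}$. Hence condition (3) cannot be dropped from Theorem \ref{thm:top}.
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{enumerate}[(I)]
\item The manifold $M^{15}_{m,e}$ of \cite{ZP2} is $M(e,e+2m)$. By Theorem \ref{thm:low}(II), for instance, all $S^7$-bundles over $S^8$ with Euler number $7$ are homeomorphic.
\item Like the Homotopy Criterion, the results for $n\geq q+2$ are stated in terms of homotopy groups which are known only in a range. We do not evaluate $\omega_C$ or $\Sigma(\xi,v)$ in general. Condition (3) of Theorem \ref{thm:top} concerns only finitely many bundles, since $\pi_{n-1}(SO(q+1))$ is finite when $n\equiv 2$ (mod $4$) and $n\geq q+2$.
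\end{enumerate}
\end{remark}

Section \ref{sec:htpy} puts the homotopy equivalences between total spaces in a normal form, and Section \ref{sec:normal} computes their normal invariants. The results for $n\geq q+2$ are proved in Section \ref{sec:high}. Section \ref{sec:div} contains two lemmas on divisibility, which are used in Section \ref{sec:low} to prove Theorem \ref{thm:low}.

\section{Homotopy equivalences of the total spaces}
\label{sec:htpy}

In Sections \ref{sec:htpy}--\ref{sec:high} we assume $n\geq q+2$. Put $N=D^n\times S^q$ and $P=\partial N$, with base point $(s_0,x_0)$, where $s_0=\infty$. Let $i_1,i_2$ be the inclusions of the factors of $P$. Characteristic maps are represented by smooth based maps. Then
\[
M_\xi=N_+\cup_{\phi_\xi}N_-,
\]
where $N_\pm$ are copies of $N$ lying over the hemispheres $D_\pm\subset S^n$, and $z\in\partial N_+$ is identified with $\phi_\xi(z)\in\partial N_-$.

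The groups $H_q(M_\xi)$ and $H_n(M_\xi)$ are infinite cyclic, with generators given by the orientations of the fibre and the base. We call a homotopy equivalence $M_{\xi'}\to M_\xi$ \emph{normalized} if it preserves both generators. Every homotopy equivalence becomes normalized after reorienting $\xi'$.

Let $F(m)$ be the monoid of based self-maps of $S^m$ of degree one. For a based map $v:S^q\to F(n-1)$, define $\psi_v$ by (\ref{equ:phipsi}) and extend it radially to $N$. It is a homeomorphism if $v$ takes values in $\Top(n-1)$, and a diffeomorphism if $v$ is a smooth map to $O(n-1)$.

For a based map $f:P\to Y$ and $\delta\in\pi_{n+q-1}(Y)$, write $f+\delta$ for the result of changing $f$ by $\delta$ on the top cell. The maps $\pr_1\psi_v$ and $\pr_1$ agree on $S^{n-1}\vee S^q$, and we define $\beta(v)$ by $\pr_1\psi_v\simeq\pr_1+\beta(v)$ relative to this wedge. This is the usual isomorphism $\pi_q(F(n-1))\cong\pi_{n+q-1}(S^{n-1})$. Likewise $\rho(\delta)$ is the adjoint of $\pr_2+\delta$.

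\begin{lemma}\label{lem:onto}
The maps $\pi_q(F(n-1))\to\pi_q(F(n))\cong\pi_q(G)$ and $\pi_q(C(n-1))\to\pi_q(C)$, for $C=O,\Top$, are onto. The element $\alpha\circ\beta$ depends only on the stable class of $\beta\in\pi_{n+q-1}(S^{n-1})$.
\end{lemma}
\begin{proof}
For $F$ and $O$ the first assertion is classical. For $\Top$ it follows from the case of $O$ by the five lemma, because $\Top(m)/O(m)\to\Top/O$ is $(m+1)$-connected for $m\geq4$ (\cite[Essay V, \S5]{KS}, \cite[\S8.7]{FQ}). If $n=4$, then $q=2$ and $\pi_2(\Top)=0$.

The kernel of stabilization on $\pi_{n+q-1}(S^{n-1})$ is zero if $n>q+2$, and is generated by the Whitehead square if $n=q+2$. Moreover $[\alpha,\alpha]=0$, since $\pr_2\phi_\xi(1\times\alpha):S^{n-1}\times S^{n-1}\to S^q$ restricts to $\alpha$ on both factors.
\end{proof}

Given $\xi$, $\xi'$ and $v$, put
\[
\chi=\phi_\xi\psi_v\phi_{\xi'}^{-1}:P\longrightarrow P.
\]
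A \emph{filling} is a map $H:N\to S^q$ extending $\pr_2\chi$.

\begin{lemma}\label{lem:filling}
A filling exists if and only if (\ref{equ:main}) holds.
\end{lemma}
\begin{proof}
Since $\pr_2\chi(s_0,x)=x$, a filling exists if and only if $\pr_2\chi\simeq\pr_2$, that is, $\pr_2\phi_\xi\psi_v\simeq\pr_2\phi_{\xi'}$. Put $\delta=\alpha\circ\beta(v)$. Comparing components, we see that $\psi_v\simeq1_P+i_1\beta(v)$ and $(\pr_1,\pr_2+\delta)\simeq1_P+i_2\delta$. As $\pr_2\phi_\xi i_1=\alpha$ and $\pr_2\phi_\xi i_2$ is the identity, we get
\[
\pr_2\phi_\xi\psi_v\ \simeq\ \pr_2\phi_\xi+\delta\ \simeq\ \pr_2\phi_\xi\circ(\pr_1,\pr_2+\delta).
\]
The adjoint of the last map is the pointwise product of $J\xi$ and $\rho(\delta)$, so it represents $J\xi+\rho(\delta)$. Free and based homotopy classes agree in the identity component of $G_{q+1}$, and the lemma follows.
\end{proof}

Let $H$ be a filling. Choose an extension $H':N\to D^n$ of $\pr_1\chi$ which preserves interiors, and put $f_H=(H',H):N\to N$. Up to homotopy relative to $P$, the choice of $H'$ is immaterial. The map $f_H$ extends $\chi$ and is the identity on $\{s_0\}\times S^q$, so it is a homotopy equivalence of pairs. Since $\chi\phi_{\xi'}=\phi_\xi\psi_v$, we obtain a homotopy equivalence
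\[
h(v,H)=\psi_v\cup f_H:\ M_{\xi'}=N_+\cup_{\phi_{\xi'}}N_-\longrightarrow N_+\cup_{\phi_\xi}N_-=M_\xi .
\]

\begin{proposition}\label{prop:normalform}
For every normalized homotopy equivalence $h:M_{\xi'}\to M_\xi$ there is $u\in\pi_q(G)$ with the following property: if $v:S^q\to F(n-1)$ is any based map with stable class $u$, then $h\simeq h(v,H)$ for some filling $H$.
\end{proposition}
\begin{proof}
By the Hurewicz theorem $h|N_-$ is homotopic to the inclusion, so we may assume that $h$ is the identity on $N_-$. Then $h|N_+$ and $\psi_v$ are maps of pairs $(N,P)\to(M_\xi,N_-)$ which agree on $\{s_0\}\times S^q$. Their adjoints lie in the first of the groups
\begin{align*}
\pi_n\big(\mathrm{Map}(S^q,M_\xi),\mathrm{Map}(S^q,N_-)\big)
&\cong\pi_n\big(\mathrm{Map}(S^q,S^n),\mathrm{Map}(S^q,D_-)\big)\\
&\cong[S^q,\Omega^nS^n].
\end{align*}
The first isomorphism holds because $\mathrm{Map}(S^q,M_\xi)\to\mathrm{Map}(S^q,S^n)$ is a fibration. The second is induced by collapsing $D_-$, and its target consists of free homotopy classes.

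As $h$ preserves the generator of $H_n$, the class of $h|N_+$ lies in $[S^q,F(n)]=\pi_q(G)$; call it $u$. The class of $\psi_v$ is the stable class of $v$. If this equals $u$, then $h|N_+$ is homotopic to $\psi_v$ through maps $(N,P)\to(M_\xi,N_-)$. Extend the homotopy over $N_-$ with values in $N_-$. The final map on $N_-$ extends $\chi$, so its second component is the required filling.
\end{proof}

Lemmas \ref{lem:onto}, \ref{lem:filling} and Proposition \ref{prop:normalform} give the Homotopy Criterion.

\section{Computation of the normal invariants}
\label{sec:normal}

Let $C=O$ or $\Top$; a $C$-isomorphism is a diffeomorphism or a homeomorphism accordingly. We use the following standard facts of surgery theory \cite{WallBook,MM,KS,FQ}.

A homotopy equivalence $f:(X',\partial X')\to(X,\partial X)$ of compact $C$-manifolds has a normal invariant $\eta(f)\in[X,G/C]$. It is defined in $[X/\partial X,G/C]$ if $f$ is a $C$-isomorphism on the boundary. Its restriction to a submanifold with trivial normal bundle is represented by the transverse inverse image. In the exact sequence
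\begin{align}
\pi_n(C)\to\pi_n(G)\to\pi_n(G/C)\xrightarrow{\ \partial\ }\pi_{n-1}(C) \label{exact:GC}
\end{align}
the groups $\pi_n(G)$ and $\pi_n(G/C)$ are the bordism groups of framed and almost framed closed $n$-manifolds, and $\partial$ is the obstruction to extending the framing. The group $\pi_n(G/\Top)$ is $\Z,0,\Z_2,0$ for $n\equiv0,1,2,3$ (mod $4$), detected by the signature and the Kervaire invariant. For even $n$ there is a class
\[
K_n\in H^n(G/\Top;A),\qquad A=\Q\ \text{ if }4\mid n,\qquad A=\Z_2\ \text{ otherwise},
\]
whose evaluation $\pi_n(G/\Top)\to A$ is injective.

Let $v$ take values in $C(n-1)$, so that $\chi$ is a $C$-isomorphism, and let $H$ be a filling. Make $H$ transverse to $x_0$ relative to $P$. Then $V=H^{-1}(x_0)$ has a trivialized normal bundle in $N\subset\R^n\times\R^{q+1}$, so it is stably framed. Its boundary is parametrized by $\chi^{-1}i_1:S^{n-1}\to P$. Attaching a disc along this map gives an almost framed closed manifold, whose class we denote by
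\[
\omega(H)\in\pi_n(G/C).
\]

\begin{lemma}\label{lem:omega}~
\begin{enumerate}[(i)]
\item The restriction of $\eta(f_H)$ to the bottom cell of $N/P\simeq S^n\vee S^{n+q}$ is $\pm\omega(H)$.
\item $\partial\omega(H)=\pm(S\xi'-S\xi+Sv\circ\alpha)$ in $\pi_{n-1}(C)$.
\item As $H$ varies, $\omega(H)$ runs through one coset of the image of $\pi_n(G_{q+1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The bottom cell is the image of $D^n\times\{x_0\}$, whose inverse image under $f_H$ is $V$. The bundle data of $f_H$ may be taken to be the stable framing of its source, and these restrict to the framing of $V$.

(ii) The stable framing of $P\subset\R^n\times\R^{q+1}$ assigns to each $C$-automorphism $g$ of $P$ a stable derivative $Dg\in[P,C]$, and $D(g_1g_2)=Dg_1\circ g_2+Dg_2$. This framing extends over both $S^{n-1}\times D^{q+1}$ and $D^n\times S^q$. Since $\phi_\xi$ extends over the first and $\psi_v$ over the second, their derivatives can be read off along the zero sections:
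\[
D\phi_\xi=S\xi\circ\pr_1,\qquad D\psi_v=Sv\circ\pr_2 .
\]
The framing of $\partial V$ differs from the one which extends over the disc by $D(\chi^{-1})\circ i_1$, where $\chi^{-1}=\phi_{\xi'}\psi_v^{-1}\phi_\xi^{-1}$. Now $\pr_2\phi_\xi^{-1}i_1$ represents $-\alpha$, and $\pr_1\psi_v^{-1}\phi_\xi^{-1}i_1$ has degree one. Hence
\[
D(\chi^{-1})\circ i_1=S\xi'+(-Sv)\circ(-\alpha)-S\xi=S\xi'-S\xi+Sv\circ\alpha .
\]

(iii) A filling is a null-homotopy of a map $S^{n-1}\to G_{q+1}$. We may assume that $H=\pr_2$ over a small disc $D'$ in the interior of $D^n$. Up to homotopy, the other fillings arise by replacing $H$ over $D'$ with the adjoint of a map $(D',\partial D')\to(G_{q+1},1)$. This changes $V$ by connected sum with the closed framed manifold which represents that map in $\pi_n(G)$.
\end{proof}

The coset in (iii) is the element $\omega_C(\xi,\xi',v)$ of the introduction.

When $v$ is constant, a filling is an element of $\pi_n(G_{q+1},SO(q+1))$ with boundary $\xi-\xi'$. Up to sign, $H\mapsto\omega(H)$ is then the Pontryagin--Thom description of the stabilization
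\begin{align}
\pi_n(G_{q+1},SO(q+1))\longrightarrow\pi_n(G/O). \label{equ:Haefliger}
\end{align}
By Haefliger \cite{Haefliger}, this map is an isomorphism for $n\leq2q-2$.

\begin{lemma}\label{lem:eta}
Let $h=h(v,H)$, and consider $\eta(h)\in[M_\xi,G/\Top]$.
\begin{enumerate}[(i)]
\item For any $v:S^q\to F(n-1)$, the restriction of $\eta(h)$ to a fibre is, up to sign, the image of $Sv\in\pi_q(G)$.
\item If $v$ takes values in $\Top(n-1)$ and $n$ is even, then $\eta(h)^*K_n=0$ if and only if $\omega(H)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On $N_+$ the map $h$ is the fibre homotopy equivalence $\psi_v$ of the trivial disc bundle over $S^q$. The transverse inverse image of the zero section under $\psi_v$ is, by definition, the normal map associated with $S^q\xrightarrow{Sv}G\to G/\Top$.

(ii) Now $h$ is a homeomorphism on $N_+$, so $\eta(h)$ is the pullback of $\eta(f_H)$ along $M_\xi\to M_\xi/N_+=N/P$. This map and the inclusion of the bottom cell of $N/P$ both induce isomorphisms on $H^n(-;A)$. Apply Lemma \ref{lem:omega}(i).
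\end{proof}

\begin{proposition}\label{prop:realize}
Let $v\in\pi_q(C(n-1))$ satisfy (\ref{equ:main}) and $\omega_C(\xi,\xi',v)=0$. If $C=\Top$, then $M_{\xi'}$ is homeomorphic to $M_\xi$. If $C=O$, then $M_{\xi'}\#\Sigma(\xi,v)$ is diffeomorphic to $M_\xi$.
\end{proposition}
\begin{proof}
Choose $H$ with $\omega(H)=0$. By Lemma \ref{lem:omega}(i), $\eta(f_H)$ is pulled back from the top cell of $N/P$. So $f_H$ is normally bordant, relative to the boundary, to the connected sum of $1_N$ with a normal map onto $S^{n+q}$. The latter has the same surgery obstruction as $f_H$, namely zero, and we may take its source to be a homotopy sphere. Since $N$ is simply connected and $n+q\geq6$, the surgery exact sequence applies, and $L_{n+q+1}(\Z)$ acts by connected sum with homotopy spheres. Therefore $\chi$ extends to a $C$-isomorphism
\[
g:N\#\Sigma\longrightarrow N
\]
for some homotopy sphere $\Sigma$. Gluing $g$ to $\psi_v$ gives $M_{\xi'}\#\Sigma\cong M_\xi$. For $C=\Top$ the sphere $\Sigma$ is standard, and we are done.

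For $C=O$, glue $g$ instead to the identity of $S^{n-1}\times D^{q+1}$. This gives $\Sigma(\xi',0)\#\Sigma\cong\Sigma(\xi,v)$. The sphere $\Sigma(\xi',0)$ is standard because $\phi_{\xi'}$ extends over $S^{n-1}\times D^{q+1}$. Hence $\Sigma\cong\Sigma(\xi,v)$.
\end{proof}

\section{Classification of $S^q$-bundles over $S^n$ for $n\geq q+2$}
\label{sec:high}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Suppose that $v$ satisfies (1)--(3). If $n\notin\{6,14,30,62,126\}$, then $\pi_n(G)\to\pi_n(G/\Top)$ is zero by the theorems of Browder \cite{Browder} and Hill, Hopkins and Ravenel \cite{HHR}. So $\partial$ is injective in (\ref{exact:GC}), and (2) and Lemma \ref{lem:omega}(ii) give $\omega_{\Top}(\xi,\xi',v)=0$. For the five remaining values of $n$ this vanishing is condition (3). In either case Proposition \ref{prop:realize} provides a homeomorphism.

Conversely, let $h:M_{\xi'}\to M_\xi$ be a homeomorphism, so that $\eta(h)=0$. Reorient $\xi'$ so that $h$ is normalized, and let $u\in\pi_q(G)$ be given by Proposition \ref{prop:normalform}. By Lemma \ref{lem:eta}(i), $u$ maps to zero in $\pi_q(G/\Top)$. By exactness and Lemma \ref{lem:onto}, it is represented by some $v:S^q\to\Top(n-1)$. Apply Proposition \ref{prop:normalform} to this $v$. We get $h\simeq h(v,H)$ for a filling $H$, and (1) follows from Lemma \ref{lem:filling}. Moreover $\omega(H)=0$: this is Lemma \ref{lem:eta}(ii) for even $n$, and is automatic for odd $n$. This gives (3), and Lemma \ref{lem:omega}(ii) gives (2).
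\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The image of $\pi_q(\Top)\to\pi_q(G)$ consists of the elements of Kervaire invariant zero. By Lemma \ref{lem:onto}, the condition on $\beta$ in (I) is therefore equivalent to the existence of $v$ satisfying (1) of Theorem \ref{thm:top}. Fix any such $v$ and a filling $H$. Since $\partial$ is injective, condition (2) is equivalent to $\omega(H)=0$. There are three cases.

If $n$ is odd, then $\omega(H)=0$.

If $n\equiv2$ (mod $4$), we use a theorem of Brumfiel, Madsen and Milgram (\cite{BMM}; see also \cite[Chapter 7]{MM}): when $n+2$ is not a power of $2$, the class $K_n$ can be chosen to vanish on $G/O$. As $h(v,H)$ is a homotopy equivalence of smooth manifolds, its normal invariant lifts to $G/O$. Thus $\omega(H)=0$ by Lemma \ref{lem:eta}(ii).

If $4\mid n$, then $\partial\omega(H)$ is either zero or of infinite order, and the same holds for $S\xi'-S\xi$. The element $Sv\circ\alpha$ has finite order, because $\Top$ is an infinite loop space and $\alpha$ lies in a positive stem. By Lemma \ref{lem:omega}(ii), $\omega(H)=0$ if and only if $S\xi'=S\xi$, that is, $p_{n/4}(\xi')=p_{n/4}(\xi)$.

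This proves (I). Part (II) follows from (I) and the Homotopy Criterion, since $p_{n/4}$ vanishes on bundles of rank $q+1<n/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
The conditions are sufficient by Proposition \ref{prop:realize}. Conversely, let $h:M_{\xi'}\to M_\xi$ be a normalized diffeomorphism. Its restriction to $\{0\}\times S^q\subset N_+$ is homotopic to the inclusion, and hence isotopic to it, as $n+q\geq2q+2$. By the uniqueness of tubular neighbourhoods we may assume that $h=\psi_v$ on $N_+$ for a smooth map $v:S^q\to O(n)$. A normalized equivalence has degree one, so $v$ takes values in $SO(n)$. After a further isotopy, $v$ is a based map to $SO(n-1)$.

Now $h|N_-$ is a diffeomorphism extending $\chi$. Its second component is a filling $H$, so (\ref{equ:main}) holds, and $\omega(H)=0$ by Lemma \ref{lem:omega}(i). Gluing $h|N_-$ to the identity of $S^{n-1}\times D^{q+1}$ shows that $\Sigma(\xi,v)\cong\Sigma(\xi',0)$, which is standard.

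If $q\equiv2,4,5,6$ (mod $8$), then $\pi_q(SO(n))=0$ and we may take $v$ constant in this argument. For $n\leq2q-2$ the map (\ref{equ:Haefliger}) is injective. So the class of $H$ is zero, and so is its boundary $\xi-\xi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(I) We use the following $2$-primary facts from Toda \cite[Chapters VII and X]{Toda}.
\begin{itemize}
\item $\bar\nu_6+\varepsilon_6\in\pi_{14}(S^6)$ has order $8$, and $\varepsilon_6\nu_{14}=0$.
\item $\pi_{17}(S^6)_{(2)}=\Z_8\{\zeta_6\}\oplus\Z_4\{\bar\nu_6\nu_{14}\}$, and the second summand is the kernel of stabilization.
\item $\bar\nu_6\nu_{14}^2$ has order $2$, and its suspension is $2\kappa_7\neq0$.
\end{itemize}
By \cite{Mimura}, $\bar\nu_6+\varepsilon_6$ lifts to the exceptional Lie group $\mathbf G_2\subset SO(7)$, and $\nu_5^2$ lifts to $SU(3)\subset SO(6)$. So there are $\xi\in\pi_{14}(SO(7))$ with $\alpha=\bar\nu_6+\varepsilon_6$, and a $2$-primary torsion element $\delta\in\pi_{11}(SO(6))$ which projects to $\nu_5^2$.

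Let $J_0:\pi_r(SO(6))\to\pi_{r+6}(S^6)$ be Whitehead's homomorphism. The element $J_0\delta$ is stably trivial because $\pi_{11}(O)=\Z$, and its Hopf invariant is the generator $\nu_{11}^2$ of $\pi_{17}(S^{11})=\Z_2$. Thus it is an odd multiple of $\bar\nu_6\nu_{14}$, and
\[
J_0(\delta\circ\nu_{11})=\bar\nu_6\nu_{14}^2=\alpha\circ\nu_{14}^2 .
\]
Let $\xi'$ be the sum of $\xi$ and the image of $\delta\circ\nu_{11}$ in $\pi_{14}(SO(7))$. Then $J\xi'=J\xi+\rho(\alpha\circ\nu_{14}^2)$, so $M_\xi\simeq M_{\xi'}$. Both manifolds are stably parallelizable, since $\pi_{14}(O)=0$.

The only nonzero element $\nu_{14}^2$ of $\pi_{20}(S^{14})$ has Kervaire invariant one. If the manifolds were homeomorphic, Corollary \ref{cor:top} would therefore give $J\xi'=\pm J\xi$. The minus sign would force $2\alpha=0$. The plus sign would force $\rho(\bar\nu_6\nu_{14}^2)=0$. This is also impossible, because suspension factors through $\rho$ by way of $F(6)\to G_7\to F(7)$.

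(II) The group $\pi_{30}^s$ contains an element of Kervaire invariant one \cite{MT,Browder}, but no such element desuspends to $S^{17}$ \cite{BJM}. As $\pi_{30}(G_{17})\to\pi_{30}(G)$ factors through $\pi_{47}(S^{17})$, the map $\pi_{30}(G_{17})\to\pi_{30}(G/\Top)$ is zero.

Since (\ref{equ:Haefliger}) is onto for $(n,q)=(30,16)$, some element of $\pi_{30}(G_{17},SO(17))$ has Kervaire invariant one. Let $\xi'$ be its boundary and let $\xi=0$. Then $J\xi'=0$ and $S\xi'\in\pi_{29}(O)=0$, so conditions (1) and (2) of Theorem \ref{thm:top} hold with $v=0$.

For any $v$ we have $\pr_2\chi=\pr_2\phi_{\xi'}^{-1}$. So the fillings and the framed manifolds $V$ do not depend on $v$, and one of them has Kervaire invariant one. By Lemma \ref{lem:omega}(iii), all of them do. The same holds for $-\xi'$. Hence (3) fails for every $v$ and every reorientation of $\xi'$.
\end{proof}

\section{Some results on divisibility in $\pi_{4k-1}(\Top)$}
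\label{sec:div}

Let $k\geq2$, $e>0$ and $\Pi=\pi_{4k-1}(\Top)$. There is an exact sequence
\begin{align}
0\to\pi_{4k}(G/\Top)=\Z\to\Pi\to\pi^s_{4k-1}\to0. \label{exact:Pi}
\end{align}
The image of $\gamma$ in $\pi^s_{4k-1}$ generates a direct summand of order $j_k$ \cite{Adams,Quillen}. If $\mu\in\Pi$ is the image of a suitable generator of $\pi_{4k}(G/\Top)$, then $j_k\gamma=\theta_k\mu$ by \cite{KM}. For $k\geq3$ we need two results of Brumfiel (\cite[\S4]{Brumfiel}; see also \cite[\S2.3]{RM2}): the number $(\theta_k,j_k)$ is the $2$-primary part of $j_k$, and there is a homomorphism $\Pi\to\Z$ sending $\gamma$ to $d_k$.

\begin{lemma}\label{lem:div}
Let $k\geq3$ and $a\in\Z$. Then $a\gamma\in e\Pi$ if and only if $m_k(e)\mid a$.
\end{lemma}
\begin{proof}
The condition $m_k(e)\mid a$ means that $(e,j_k)\mid a$ and $e\mid ad_k$. These two conditions are necessary, as one sees by mapping $\Pi$ to $\pi^s_{4k-1}$ and to $\Z$. Suppose that they hold. It suffices to show that $a\gamma\in e\Pi_{(p)}$ for each prime $p$.

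If $p$ is odd and divides $j_k$, then $p\nmid d_k$, so $e$ divides $a$ in $\Z_{(p)}$.

For all other $p$, including $p=2$, the number $r=\theta_k/j_k$ is $d_k$ times a unit of $\Z_{(p)}$. Write
\[
a\gamma=a(\gamma-r\mu)+ar\mu .
\]
The first term lies in $e\Pi_{(p)}$ because $j_k(\gamma-r\mu)=0$ and $a\in e\Z+j_k\Z$. The second does because $e\mid ad_k$.
\end{proof}

For $\zeta\in\pi_{n-1}(\Top)$, let $w_n(\zeta)\in\Z_2$ be the $n$-th Stiefel--Whitney number of the corresponding stable bundle over $S^n$.

\begin{lemma}\label{lem:div8}
Let $k=2$ and $a,b\in\Z$. There is $\zeta\in\Pi$ with $a\gamma=e\zeta$ and $w_8(\zeta)\equiv b$ (mod $2$) if and only if $a\equiv eb$ (mod $2e/(e,7)$).
\end{lemma}
\begin{proof}
Since $\gamma$ maps to a generator of $\pi_7^s=\Z_{240}$, the sequence (\ref{exact:Pi}) shows that $\Pi$ has generators $\gamma,\mu$ and the single relation $240\gamma=28\mu$. Also $w_8(\gamma)=1$ and $w_8(\mu)=0$. For $\zeta=a_1\gamma+a_2\mu$, the equation $a\gamma=e\zeta$ means that
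\[
a-ea_1=240r,\qquad ea_2=28r\qquad\text{for some }r\in\Z .
\]
The second equation can be solved for $a_2$ exactly when $e/(e,28)$ divides $r$. Hence a solution with $a_1\equiv b$ (mod $2$) exists if and only if
\[
a-eb\ \in\ 2e\Z+\frac{240e}{(e,28)}\Z=\frac{2e}{(e,7)}\Z .\qedhere
\]
\end{proof}

\section{Classification of $S^q$-bundles over $S^n$ for $n\leq q+1$}
\label{sec:low}

Suppose first that $n=q+1\geq6$ is even. We compare two sphere bundles by gluing their disc bundles $D(\xi)$ and $D(\xi')$. In the smooth category this is the method of Wall, Wilkens and Crowley (see \cite{Crowley}). We also apply it to PL block bundles, using that $\pi_{n-1}(PL)=\pi_{n-1}(\Top)$ \cite{KS}.

For vector bundles of rank $n$ over $S^n$, stabilization is onto, and its kernel is generated by the tangent bundle of $S^n$, of Euler number $2$. The same holds for block bundles, since $PL/\widetilde{PL}(n)\simeq G/G_n$ and $O/O(n)\to G/G_n$ is an isomorphism on homotopy groups through dimension $n$ \cite{RS,Haefliger}. So in both cases the oriented bundles correspond bijectively to the pairs consisting of an Euler number $b$ and a stable class $\zeta$ with $w_n(\zeta)\equiv b$ (mod $2$).

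Let $\xi,\xi'$ have Euler number $e>0$, and let $\epsilon=\pm1$. Consider the following equations in $t,b\in\Z$ and $\zeta\in\pi_{n-1}(C)$:
\begin{align}
t^2-eb=\epsilon,\qquad S\xi'=tS\xi-e\zeta,\qquad w_n(\zeta)\equiv b \pmod 2. \label{equ:tb}
\end{align}
Given a solution, attach two $n$-handles to $D^{2n}$ along spheres with linking number $t$. Frame the first by $\xi$, and the second by the bundle with invariants $b$ and $\zeta$. The resulting handlebody $W_0$ is smooth for $C=O$ and PL for $C=\Top$. Its middle homology has a basis $x,z$ with
\begin{align}
x\cdot x=e,\quad x\cdot z=t,\quad z\cdot z=b,\qquad \tau(x)=S\xi,\quad \tau(z)=\zeta, \label{equ:form}
\end{align}
where $\tau:H_n(W_0)\to\pi_{n-1}(C)$ is the homomorphism given by the stable tangent bundle. The form is unimodular, so $\partial W_0$ is a homotopy sphere.

\begin{proposition}\label{prop:glue}
There is a homeomorphism $M_{\xi'}\to M_\xi$ of degree $\epsilon$ if and only if (\ref{equ:tb}) has a solution for $C=\Top$. There is a diffeomorphism of degree $\epsilon$ if and only if (\ref{equ:tb}) has a solution for $C=O$ such that $\partial W_0$ is the standard sphere.
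\end{proposition}
\begin{proof}
Let $h$ be a $C$-isomorphism of degree $\epsilon$. Then $W=D(\xi)\cup_h(-\epsilon D(\xi'))$ is a closed oriented $(n-1)$-connected $2n$-manifold with $H_n(W)\cong\Z^2$. The zero sections give primitive classes $x,x'$ with
\[
x\cdot x=e,\qquad x\cdot x'=0,\qquad x'\cdot x'=-\epsilon e .
\]
Complete $x$ to a basis $x,z$ and define $t,b,\zeta$ by (\ref{equ:form}). Unimodularity gives $(t,e)=1$, so the orthogonal complement of $x$ is generated by $tx-ez$. Changing the sign of $z$ if necessary, we have $x'=tx-ez$. Computing $x'\cdot x'$ and $\tau(x')$ gives the first two equations of (\ref{equ:tb}), and Wu's formula gives the third. In the smooth case, $W$ minus an open disc is diffeomorphic to $W_0$ by \cite{Wall62}, so $\partial W_0$ is standard.

Conversely, take a solution and cap off $W_0$ with a disc to get a closed manifold $W$. In the PL case this is always possible. The union of $D^{2n}$ and the first handle is $D(\xi)$. The dual handle decomposition shows that the closure of its complement, after pushing $D(\xi)$ off its boundary along a collar, consists of a disc and one $n$-handle. The attaching sphere is unknotted, so this complement is a disc bundle, or block bundle, over $S^n$.

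Its zero section is primitive and orthogonal to $x$, so it can be oriented to represent $x'=tx-ez$. By (\ref{equ:tb}), $x'\cdot x'=-\epsilon e$ and $\tau(x')=S\xi'$. Hence the complement is isomorphic to $-\epsilon D(\xi')$. Comparing boundaries gives $M_\xi\cong\epsilon M_{\xi'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
(I) Only necessity needs proof. Let $M_\xi$ and $M_{\xi'}$ be homeomorphic. If $n=q+1$, their homology shows that the Euler numbers agree up to sign.

Suppose that $n\leq q$ or that the Euler numbers vanish. Then both bundles have sections. The stable tangent bundle of $M_\xi$ is the pullback of $S\xi$, so the image of the induced map $\pi_n(M_\xi)\to\pi_{n-1}(\Top)$ is generated by $S\xi$. Since $\pi_{n-1}(O)$ is $0$, $\Z_2$ or $\Z$, it follows that $S\xi'=\pm S\xi$. If $n\leq q$, or if $n=q+1$ is even, this gives $\xi'=\pm\xi$.

If $n=q+1$ is odd, the homotopy classification of bundles with sections \cite{JW1} allows us to reorient $\xi'$ so that $J\xi'=J\xi$. As $\pi_{n-1}(O)$ has order at most $2$, we also have $S\xi'=S\xi$. Thus $\xi'-\xi$ is fibre homotopy trivial, and is either zero or the tangent bundle of $S^n$. That tangent bundle is fibre homotopy trivial only for $n=3,7$, when it is trivial. So $\xi'=\xi$.

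There remains the case $n=q+1\equiv2$ (mod $4$), with both Euler numbers equal to $e>0$ after reorienting. Here $e$ is even, so $t$ is odd in (\ref{equ:tb}), and $S\xi'-S\xi\in2\pi_{n-1}(\Top)$. The group $\pi_{n-1}(O)$ is $0$ or $\Z_2$, and it maps isomorphically onto a direct summand of $\pi^s_{n-1}$ \cite{Adams}. Hence $S\xi'=S\xi$ and $\xi'=\xi$.

(II) By Proposition \ref{prop:glue}, a homeomorphism of degree $\epsilon$ exists if and only if there are $t,b,\zeta$ with $eb=t^2-\epsilon$, $(tc-c')\gamma=e\zeta$ and $w_8(\zeta)\equiv b$ (mod $2$). Apply Lemma \ref{lem:div8} with $a=tc-c'$, noting that $eb\equiv-eb$ (mod $2e$).

(III) For $k\geq3$ the homomorphism $w_{4k}$ vanishes, by the solution of the Hopf invariant one problem. So $e$ and $b$ are even in (\ref{equ:tb}), and reduction modulo $4$ shows that $\epsilon=1$. The equations become
\[
t^2\equiv1\pmod{2e},\qquad (tc-c')\gamma\in e\,\pi_{4k-1}(C).
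\]
For $C=\Top$, Lemma \ref{lem:div} gives (1).

For $C=O$ the second condition is $c'\equiv tc$ (mod $e$), and it remains to identify $\partial W_0$. The intersection form is even, of rank $2$ and determinant $-1$, so it has a hyperbolic basis $y_1,y_2$. Put $\tau(y_i)=c_i\gamma$. Then $W_0$ is the plumbing of the two bundles with Euler number $0$ and stable classes $c_i\gamma$, and $\partial W_0=c_1c_2\Sigma_Q$ by the bilinearity of the plumbing pairing \cite{Wall62}. Computing the square of the linear form $\tau$ in the basis $y_1,y_2$ and in the rational orthogonal basis $x,x'$, we find
\[
2c_1c_2=\frac{c^2-c'^2}{e}.
\]
Thus $\partial W_0$ is standard if and only if $c'^2\equiv c^2$ (mod $2e\sigma_k$), which proves (2).
\end{proof}

\end{document}
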